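# A closed formula for the virtual cohomological dimension of Out(A_Γ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite graph Γ we give a closed formula for the virtual cohomological dimension of Out(A_Γ) and of its untwisted subgroup. The first is realised by a nilpotent subgroup and the second by a free abelian subgroup. This answers two questions of Day, Sale and Wade and proves a conjecture of Millard and Vogtmann.

## 1. Introduction

Let Γ be a finite nonempty simplicial graph with vertex set V, and let $A_\Gamma$ be its right-angled Artin group. A *twist* is a transvection $v\mapsto vw$ with v and w adjacent. The *untwisted subgroup* $U(A_\Gamma)\le \mathrm{Out}(A_\Gamma)$ of [CSV] is generated by graph symmetries, inversions, partial conjugations and the transvections that are not twists.

### Previous results

Bux, Charney and Vogtmann [BCV] proved that $\operatorname{vcd}\mathrm{Out}(A_\Gamma)=e+2\ell-3$ when Γ is a tree, not a star, with e edges and ℓ leaves. If Γ is connected, has no triangles or squares, and is not a tree, they proved
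$$\pi+2\ell-1\le \operatorname{vcd}\mathrm{Out}(A_\Gamma)\le \pi+2\ell-1-2\chi(\Gamma).$$
Here π is the number of *pieces*, the maximal 2-connected subgraphs (bridges included).

The best general result is due to Day, Sale and Wade [DSW]. Using the decomposition theory of Day and Wade [DW], they gave a recursive algorithm that computes the vcd of $\mathrm{Out}(A_\Gamma)$ and of $U(A_\Gamma)$. They asked for a closed formula in terms of Γ. They also conjectured that $\mathrm{Out}(A_\Gamma)$ has a polycyclic subgroup whose Hirsch length equals the vcd.

Millard and Vogtmann [MV] defined the *principal rank*, the largest rank of a free abelian subgroup of $U(A_\Gamma)$ generated by Γ-Whitehead automorphisms. They proposed that it always equals $\operatorname{vcd}U(A_\Gamma)$, and proved this under a condition on Γ. Corrigan [Co] proved it for a further class of graphs and posed the general case as an open question.

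### New results

We identify subsets of V with the subgraphs they induce. For $X\subseteq V$ we write:

* $\omega(X)$ for the largest size of a clique in X, with $\omega(\emptyset)=0$;
* $\partial X$ for the set of vertices outside X with a neighbour in X;
* $X^\perp=\{v: X\subseteq \operatorname{lk}v\}$ and $Z(X)=\{x\in X: X\subseteq\operatorname{st}x\}$.

The vertices of $Z(V)$ are *central*. A set is *large* if it has at least two vertices.

A *full component* of $S\subseteq V$ is a component C of $\Gamma-S$ with $\partial C=S$. We call S a *separator* if it has at least two full components. These are the minimal vertex separators of graph theory. The empty set is a separator exactly when Γ is disconnected.

If a separator S has large full components $C_1,\dots,C_k$ and $m=m(S)$ one-vertex full components, put
$$c(S)=(k+2m-2)\,\omega(S^\perp)+\sum_{i=1}^k\omega(C_i\cap S^\perp).$$
Let $p(\Gamma)$ be the number of distinct inclusion-maximal sets among the links of non-central vertices. Let $t(\Gamma)$ be the number of edges for which the star of one endpoint contains the star of the other. Finally put
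$$u(\Gamma)=\sum_{S\text{ separator}}c(S)-p(\Gamma).$$
Only separators with $S^\perp\neq\emptyset$ contribute. These are the boundaries of components of the graphs $\Gamma-\operatorname{st}x$, so there are fewer than $|V|^2$ of them.

**Theorem A.** *For every finite nonempty graph Γ,*
$$\operatorname{vcd}\mathrm{Out}(A_\Gamma)=u(\Gamma)+t(\Gamma)\qquad\text{and}\qquad \operatorname{vcd}U(A_\Gamma)=u(\Gamma).$$
*Moreover:*

1. *$\mathrm{Out}(A_\Gamma)$ contains a finitely generated torsion-free nilpotent subgroup of Hirsch length $u(\Gamma)+t(\Gamma)$.*
2. *$U(A_\Gamma)$ contains a free abelian subgroup of rank $u(\Gamma)$ generated by Γ-Whitehead automorphisms. Hence $\operatorname{vcd}U(A_\Gamma)$ equals the principal rank.*

In the setting of [BCV], the two bounds are replaced by an exact value.

**Corollary B.** *Let Γ be connected, triangle-free and not a star. Then $\operatorname{vcd}\mathrm{Out}(A_\Gamma)$ is the rank of a free abelian subgroup. If Γ also has no squares, then*
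$$\operatorname{vcd}\mathrm{Out}(A_\Gamma)=\pi+2\ell+2\pi_c+\sigma-3.$$
*Here $\pi_c$ is the number of pieces containing a cycle, and $\sigma=\sum_B\sum_{x\in B}\big(b_0(B-\operatorname{st}x)-1\big)$, where B runs over those pieces and $b_0$ counts components.*

The conjecture of [DSW] is also stated there for relative automorphism groups. We do not treat that version.

For the upper bound we build a subnormal series, as in [DW]. Ours is indexed explicitly by separators and is constructed directly from generators. For the lower bound we use multipliers with maximal links, as in [BCV] and [MV]. At a single separator our abelian group is modelled on the one in [DSW]. The new ingredient is a rule, (A2) below, that makes the groups at different separators commute.

## 2. Preliminaries

### 2.1 Quoted results

Write $A_X=\langle X\rangle$ and $\iota_g(h)=ghg^{-1}$. The outer class of an automorphism φ is $[\varphi]$.

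**(Q1)** [L, S] The group $\mathrm{Aut}(A_\Gamma)$ is generated by graph symmetries, inversions, transvections $v\mapsto vw$ (for $v\ne w$, $\operatorname{lk}v\subseteq\operatorname{st}w$), and conjugations of a component of $\Gamma-\operatorname{st}x$ by x. The centraliser of a vertex v is $A_{\operatorname{st}v}$. The centre of $A_X$ is $A_{Z(X)}$.

**(Q2)** The outer automorphism group of a right-angled Artin group is virtually torsion-free and has finite vcd [ChV]. We have $\operatorname{vcd}\mathrm{GL}_h(\mathbb Z)=\binom h2$ [BS], and $\operatorname{vcd}\mathrm{Out}(F_m)=2m-3$ for $m\geq2$ [CuV].

**(Q3)** [Br, Ch. VIII] The vcd does not increase on passing to subgroups. If G and $G/N$ are virtually torsion-free, then $\operatorname{vcd}G\le\operatorname{vcd}N+\operatorname{vcd}G/N$. The vcd of a finitely generated nilpotent group is its Hirsch length.

**(Q4)** [DSW, Theorem A] Let $B=A_{\Delta_1}*\dots*A_{\Delta_k}*F_m$, with all $\Delta_i$ nonempty, $k\ge1$ and $k+m\ge2$. The group of outer automorphisms of B that act on each $A_{\Delta_i}$ as conjugation by some element of B has vcd equal to
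$$(k+2m-2)\max_i\omega(\Delta_i)+\sum_i\big(\omega(\Delta_i)-|Z(\Delta_i)|\big).$$

We also use that free factors are malnormal.

### 2.2 Separators

Let $\mathcal S_x$ be the set of separators contained in $\operatorname{lk}x$. For $S\in\mathcal S_x$, the component $C_S(x)$ of $\Gamma-S$ containing x is full.

A *maximal link* is one of the $p=p(\Gamma)$ sets counted above. Fix a set $V_0$ of non-central vertices containing exactly one vertex with each maximal link. For each non-central v choose $\hat v\in V_0$ with $\operatorname{lk}v\subseteq\operatorname{lk}\hat v$. Let $n'$ be the number of non-central vertices.

The one-vertex full components of a separator S are the vertices with link S. Hence S is a maximal link exactly when $S^\perp$ is nonempty and meets no large full component. In that case put $\varepsilon(S)=1$, and otherwise put $\varepsilon(S)=0$.

**Lemma 1.**

(a) *A nonempty connected set C is a component of $\Gamma-\operatorname{st}x$ if and only if $x\notin C$ and $\partial C\subseteq\operatorname{lk}x$. In that case $\partial C\in\mathcal S_x$. For $S\in\mathcal S_x$, the components of $\Gamma-\operatorname{st}x$ with boundary S are the full components of S other than $C_S(x)$. In particular, $\mathcal S_x=\emptyset$ if and only if x is central.*

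(b) *If S is a separator, $s\in S$ and $\operatorname{lk}s\subseteq\operatorname{st}y$, then $y\in S$.*

(c) *If $x\in V_0$, every component of $\Gamma-\operatorname{st}x$ that meets $V_0$ is large.*

(d) *If $v\neq w$ and $\operatorname{st}v\subseteq\operatorname{st}w$, then $w\in V_0\cup Z(V)$.*

(e) *$\sum_S(m(S)-\varepsilon(S))=n'-p$.*

*Proof.* (a) The first statement is immediate. The component of $\Gamma-\partial C$ containing x is full and differs from C, so $\partial C$ is a separator. The rest follows.

(b) The vertex s has neighbours in two components of $\Gamma-S$. If $y\notin S$, then $\operatorname{st}y$ meets only one component.

(c) A one-vertex component $\{y\}$ has $\operatorname{lk}y\subseteq\operatorname{lk}x$ and $y\neq x$, so $y\notin V_0$.

(d) Suppose $\operatorname{lk}w\subseteq\operatorname{lk}w'$ with $w'\ne w$. Then $v\in\operatorname{lk}w'$, so $w'\in\operatorname{st}v\subseteq\operatorname{st}w$. Thus $w'\in\operatorname{lk}w\subseteq\operatorname{lk}w'$, which is absurd.

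(e) If v is non-central and $v\notin V_0$, then $\{v\}$ is a component of $\Gamma-\operatorname{st}\hat v$, so $\operatorname{lk}v$ is a separator. Conversely, for a separator S, the $m(S)$ vertices with link S are non-central, and exactly $\varepsilon(S)$ of them lie in $V_0$. ∎

### 2.3 Moves

An *end* E is one of the following:

* a large full component C of some separator, with *support* C;
* a symbol $v^+$ or $v^-$ for a vertex v, with *support* $C=\{v\}$.

Put $\partial E=\partial C$. Suppose $g\in A_\Gamma$ commutes with $\partial E$. Let $\mu(E,g)$ be the endomorphism that fixes $V-C$ and acts on C by
$$v\mapsto gvg^{-1}\ \ (E=C\text{ large}),\qquad v\mapsto gv\ \ (E=v^+),\qquad v\mapsto vg^{-1}\ \ (E=v^-).$$
A *move* is an automorphism $\mu(E,x)$, where x is a vertex outside C and $\partial E\subseteq\operatorname{st}x$. It has *multiplier* x, *support* C and *boundary* $\partial E$.

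The move is *standard* if $x\notin\partial E$, that is, if C is a component of $\Gamma-\operatorname{st}x$. Let $\mathcal E_x$ be the set of ends supported on components of $\Gamma-\operatorname{st}x$. Standard moves with multiplier x commute. For $f:\mathcal E_x\to\mathbb Z$ put
$$\varphi_{x,f}=\prod_{E\in\mathcal E_x}\mu(E,x)^{f(E)}.$$
Since $\varphi_{x,1}=\iota_x$, adding a constant to f does not change the outer class. The $\varphi_{x,f}$ with f taking values in $\{0,1\}$ are Γ-Whitehead automorphisms in the sense of [MV].

A non-standard move with one-vertex support is a twist or the inverse of one; we call both twists. A non-standard move with large support C conjugates $C-\operatorname{st}x$, which is a union of components of $\Gamma-\operatorname{st}x$. So every move that is not a twist has the form $\varphi_{x,f}$.

The finite group generated by inversions and graph symmetries permutes the moves up to inverses, and preserves standardness. By (Q1), the moves generate a finite-index subgroup of $\mathrm{Out}(A_\Gamma)$. Likewise the standard moves generate a finite-index subgroup of $U(A_\Gamma)$.

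The following rules are checked on generators. In (R2) and (R3), $\alpha=\mu(E,x)$ is a move with support C and ψ is an automorphism.

**(R1)** Let x and y be commuting vertices. Suppose one automorphism multiplies each vertex on the left and right by powers of x, and another does so by powers of y. If both fix x and y, they commute.

**(R2)** If ψ fixes C pointwise and preserves $A_{V-C}$, then $\psi\alpha\psi^{-1}$ is given by the formula for $\mu(E,\psi(x))$. If ψ also fixes x, it therefore commutes with α.

**(R3)** If C is large, and ψ preserves $A_C$ and fixes $V-C$ pointwise, then ψ commutes with α.

**(R4)** Let C be a large full component of a separator S, and let $y\in C\cap S^\perp$. Then $\mu(C,y)=\iota_y\varphi_{y,f}^{-1}$, where f is the indicator function of the ends supported on the other components of $\Gamma-S$. All these ends have boundary contained in S.

## 3. A subnormal series

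We assign a *level* to each move. If its boundary S is a separator, its level is S. Otherwise it is a twist supported on a vertex v, and its level is the class $[v]=\{w:\operatorname{st}w=\operatorname{st}v\}$. Separator levels and class levels are regarded as distinct, and every separator counts as a level.

The *size* of a level is $|S|$ or $|\operatorname{lk}v|$ respectively. We note two facts.

* If $|[v]|\geq 2$, no vertex of $[v]$ has a separator as its link, by Lemma 1(b). So the moves of a class level $[v]$ are all the moves supported on a single vertex of $[v]$.
* Moves with the same boundary have the same level, because a non-separator has at most one full component.

List the levels as $\lambda_1,\dots,\lambda_J$ in order of non-decreasing size. Let $G_j\le\mathrm{Out}(A_\Gamma)$ be generated by the moves of levels $\lambda_1,\dots,\lambda_j$. Then $G_0=1$, and $G_J$ has finite index.

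**Lemma 2.** *$G_{j-1}$ is normal in $G_j$.*

*Proof.* Let $\alpha=\mu(E,x)$ be a move of level earlier than $\lambda_j$, with support C and boundary S. Let β be a move of level $\lambda_j$ or its inverse, with multiplier y, support D and boundary T. Then $|T|\ge|S|$ and $T\neq S$, so $T\not\subseteq S$.

Let $H\le\mathrm{Aut}(A_\Gamma)$ be generated by the inner automorphisms and the moves with boundary contained in S. Its image lies in $G_{j-1}$. We show that $\beta\alpha\beta^{-1}\in H$.

*Case 1: x and y commute.*

We first show $C\ne\{y\}$. Otherwise $S=\operatorname{lk}y$, and $T\subseteq\operatorname{st}y$ forces $y\in T$. If T is a separator, y has neighbours in two full components, so $|S|\ge(|T|-1)+2$, a contradiction. If T is not a separator, then $D=\{d\}$ with $d\neq y$ and $\operatorname{st}d\subseteq\operatorname{st}y$. Since $|T|\geq|S|$, the stars are equal. Then α and β have the same level, again a contradiction.

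So α fixes x and y. If $D\ne\{x\}$, so does β, and (R1) applies. If $D=\{x\}$, then $\beta(x)=xy^{e}$ with $e=\pm1$, and $S\subseteq\operatorname{st}x\subseteq\operatorname{st}y$. Evaluating on generators gives $\beta\alpha\beta^{-1}=\alpha\,\mu(E,y)^e$. If $y\notin C$, then $\mu(E,y)$ is a move with boundary S. If $y\in C$, it lies in H by (R4).

*Case 2: x and y do not commute, and β is a twist, with $D=\{d\}$.*

We have $S\subseteq \operatorname{st}x$ and $x\notin\operatorname{st}y\supseteq\operatorname{st}d$. So $d\neq x$, and neither d nor y lies in S. As d and y are adjacent, they are both in C or both outside C. Then β commutes with α, by (R3) or (R2) respectively.

*Case 3: x and y do not commute, and $\beta=\varphi_{y,f}$.*

Again $y\notin S$. We may multiply β on the left by elements of H. So we may add a constant to f, and may change f freely on ends with boundary contained in S.

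(i) Suppose $y\notin C$ and $S\subseteq\operatorname{st}y$. Then C is a component of $\Gamma-\operatorname{st}y$. Make f vanish on the ends supported on C. Since $\beta(x)\in\langle x,y\rangle$, rule (R2) gives
$$\beta\alpha\beta^{-1}=\mu(E,\beta(x))\in\langle\mu(E,x),\mu(E,y)\rangle\le H.$$

(ii) Suppose $y\notin C$ and there is $s\in S-\operatorname{st}y$. Then $C\cup\{s,x\}$ is connected and avoids $\operatorname{st}y$, so it lies in a large component of $\Gamma-\operatorname{st}y$. Add a constant to make f vanish there. Then β commutes with α by (R2).

(iii) Suppose $y\in C$. Each component of $\Gamma-\operatorname{st}y$ meets S, or avoids $C\cup S$, or lies in C.

A component meeting S contains x, so there is at most one. If it exists, then $C\neq\{y\}$, so S is a separator, and the component is large by Lemma 1(b). Add a constant to make f vanish on it.

A component avoiding $C\cup S$ has no neighbour in C, and its boundary lies in $\operatorname{lk}y\subseteq C\cup S$. So its boundary lies in S, and we make f vanish on its ends.

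Now β moves only vertices of $C-\{y\}$. Either β is trivial, or C is large and (R3) applies. ∎

## 4. The upper bound

For a class level $\lambda_j=[v]$, let $h=|[v]|$ and let q be the number of vertices w with $\operatorname{st}w\supsetneq\operatorname{st}v$. Put $t_j=\binom h2+hq$. For a separator level $\lambda_j=S$, put $t_j=m(S)\,|Z(S)|$. This is the number of pairs $(v,w)$ with $\operatorname{lk}v=S$ and $\operatorname{st}v\subsetneq\operatorname{st}w$. Each edge counted by $t(\Gamma)$ is counted at exactly one level, so
$$\sum_j t_j=t(\Gamma).\tag{1}$$

### 4.1 Class levels

Let $\lambda_j=[v]$, and let $M\le\mathrm{Aut}(A_\Gamma)$ be generated by the moves of this level. The set $\{w:\operatorname{st}w\supseteq\operatorname{st}v\}$ is a clique. The group M preserves the free abelian group on this clique and fixes every vertex outside $[v]$. So M embeds in $\mathbb Z^{hq}\rtimes\mathrm{GL}_h(\mathbb Z)$, and an element of M that fixes the homology classes of the vertices of $[v]$ is trivial.

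Earlier moves fix these homology classes. Hence $G_j/G_{j-1}\cong M$, and
$$\operatorname{vcd}G_j-\operatorname{vcd}G_{j-1}\le t_j.\tag{2}$$

### 4.2 Accounting for inner automorphisms

For $S\in\mathcal S_x$, let $a_{x,S}$ be the automorphism that conjugates by x all components of $\Gamma-\operatorname{st}x$ with boundary S. Let $\Lambda_x\le G_J$ be the abelian group generated by the classes $[a_{x,S}]$, $S\in\mathcal S_x$. The product of these classes is trivial. Define
$$r_j(x)=\operatorname{rank}\big((\Lambda_x\cap G_j)/(\Lambda_x\cap G_{j-1})\big).$$
Then
$$\sum_j\sum_x r_j(x)=\sum_x\operatorname{rank}\Lambda_x\le\sum_{x\notin Z(V)}(|\mathcal S_x|-1)=\sum_S|S^\perp|-n'.\tag{3}$$

**Lemma 3.** *If $\mu(C,x)$ is a move with C large and $x\in\partial C$, then $[\mu(C,x)]\in\Lambda_x$.*

*Proof.* Let D and D′ be components of $\Gamma-\operatorname{st}x$ with $D\subseteq C$ and $\partial D'=\partial D$. It suffices to show $D'\subseteq C$. The set C is connected and contains a neighbour of x, so $\partial D$ meets C. Hence D′ meets $C\cup\partial C$. It is connected and avoids $\partial C\subseteq\operatorname{st}x$, so it lies in C. ∎

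### 4.3 Separator levels

Fix a separator $\lambda_j=S$ with full components $C_1,\dots,C_k$ (large) and $\{v_1\},\dots,\{v_m\}$. Put
$$L=S^\perp,\qquad Z=Z(S),\qquad\Delta_i=C_i\cap L,\qquad I=\{i:\Delta_i=\emptyset\}.$$
The multipliers at this level lie in $L\sqcup Z$, and $A_{L\cup Z}=A_L\times A_Z$. The group $A_L$ is the free product of the $A_{\Delta_i}$ and the free group on $v_1,\dots,v_m$.

Let $M\le\mathrm{Aut}(A_\Gamma)$ be generated by the moves of level S. By induction on word length, every $\varphi\in M$ has the following form.

> (∗) It fixes all vertices outside the full components. It acts on $C_i$ as conjugation by $g_iz_i$, with $g_i\in A_L$ and $z_i\in A_Z$. It sends each of $v_1,\dots,v_m$ into $A_L\times A_Z$.

Choose $b_i\in C_i$ for each $i\in I$, and put $B=A_L*\big(\ast_{i\in I}\langle b_i\rangle\big)\le A_\Gamma$. The group M preserves $\langle B,Z\rangle$ and fixes Z. Killing Z therefore gives a homomorphism $M\to\mathrm{Aut}(B)$, $\varphi\mapsto\bar\varphi$. Let $\rho:M\to\mathrm{Out}(B)$ be the induced map. If $L=\emptyset$, every $\bar\varphi$ is the identity.

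**Lemma 4.** *$\operatorname{vcd}\rho(M)\le c(S)-\varepsilon(S)-\sum_i|Z(\Delta_i)|$.*

*Proof.* If $L=\emptyset$, both sides are 0. If some $\Delta_i\neq\emptyset$, then $\varepsilon(S)=0$. The bound is then (Q4), applied to the k factors $A_{\Delta_i}$ ($i\notin I$) and $\langle b_i\rangle$ ($i\in I$) of B.

Otherwise $A_L=F_m$ with $m\geq1$, and the right side is $k+2m-3$. If $m=1$, then $\rho(M)$ is generated by the k commuting conjugations of the $b_i$ by $v_1$. Their product is inner, so the vcd is at most $k-1$.

If $m\ge2$, restriction gives a homomorphism $\rho(M)\to\mathrm{Out}(F_m)$. An element of its kernel has a unique representative fixing $F_m$, and this conjugates each $b_i$ by an element of $F_m$. So the kernel embeds in $F_m^k$. Now apply (Q2) and (Q3). ∎

**Lemma 5.** *If $\varphi\in M$ and $[\varphi]\in G_{j-1}$, then $\rho(\varphi)=1$.*

*Proof.* We may assume $L\ne\emptyset$. Let P be the group of automorphisms ψ of $A_\Gamma$ such that
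$$\psi(A_Z)=A_Z,\qquad\psi(x)\in xA_Z\ \ (x\in L),\qquad\psi(A_{C_i\cup S})=A_{C_i\cup S}\ \ (i\in I).$$
We claim that every move β of earlier level lies in $\mathrm{Inn}(A_\Gamma)\cdot P$. Let β have multiplier y, support D and boundary T. Since $|T|\le|S|$ and $T\ne S$, we have $S\not\subseteq T$.

Suppose first that $D=\{d\}$. Then $d\notin L$, because $S\not\subseteq\operatorname{lk}d$. If $d\in S$, then $y\in S$ by Lemma 1(b). If moreover $d\in Z$, then y is adjacent to d and $S-\{d\}\subseteq\operatorname{lk}d\subseteq\operatorname{st}y$, so $y\in Z$. If $d\in C_i$, then $\operatorname{st}y$ contains a neighbour of d in $C_i$, so $y\in C_i\cup S$. Hence $\beta\in P$.

Now suppose D is large, so that β conjugates D by y. There are three cases.

* *$y\in S$.* Then β fixes $L\cup Z$ and preserves each $A_{C_i\cup S}$.
* *$y\notin S\cup L$.* Choose $s\in S-\operatorname{st}y$, and let $D_0$ be the component of $\Gamma-\operatorname{st}y$ containing s. One of β and $\iota_y^{-1}\beta$ fixes $D_0\cup\operatorname{st}y$ pointwise. This set contains $\operatorname{st}s\supseteq L\cup Z$. If $y\notin C_i$, it also contains $C_i\cup S$, since $C_i\cup(S-\operatorname{st}y)$ is connected and avoids $\operatorname{st}y$. If $y\in C_i$, then $A_{C_i\cup S}$ is preserved because it contains y.
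* *$y\in L$.* Choose $s\in S-T$, and let $D_0$ be the component of $\Gamma-T$ containing s. Each vertex of $L-\operatorname{st}y$, and each $C_i$ with $i\in I$, avoids $\operatorname{st}y\supseteq T$ and is adjacent to s. So they all lie in $D_0$. Since D is also a component of $\Gamma-T$, one of β and $\iota_y^{-1}\beta$ fixes $D_0\cup\operatorname{st}y$ pointwise. This set contains $L\cup S\cup\bigcup_{i\in I}C_i$.

This proves the claim. Hence $\varphi=\iota_g\psi$ for some $g\in A_\Gamma$ and $\psi\in P$.

Let η be the retraction of $A_\Gamma$ onto $A_L*\big(\ast_{i\in I}A_{C_i}\big)$ that kills all other vertices. For $x\in L$ we have $\eta(g)x\eta(g)^{-1}=\eta\varphi(x)=\bar\varphi(x)\in A_L$. By malnormality, $\eta(g)\in A_L$. For $i\in I$,
$$g_ib_ig_i^{-1}=\eta\varphi(b_i)\in\eta(g)A_{C_i}\eta(g)^{-1},$$
so $\eta(g)^{-1}g_i\in A_{C_i}\cap A_L=1$. Thus $\bar\varphi$ is conjugation by $\eta(g)$. ∎

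By Lemmas 2 and 5, ρ factors through surjections $M\to G_j/G_{j-1}\to\rho(M)$. Let N be the kernel of the second map.

**Lemma 6.** *N is a finitely generated abelian group, and*
$$\operatorname{rank}N\le t_j+\sum_{x\in V}r_j(x)-\sum_i\big(|\Delta_i|-|Z(\Delta_i)|\big).$$

*Proof.* Let $\varphi\in\ker\rho$. Since $\bar\varphi$ preserves the free factor $A_L$, it is conjugation by some $g\in A_L$. (Take $g=1$ if $L=\emptyset$.) Let θ conjugate all non-full components of $\Gamma-S$ by g and fix the other vertices. By Lemma 1(a), θ is a product of standard moves with boundary strictly contained in S, and their inverses. So $\varphi'=\theta\iota_g^{-1}\varphi$ has the same image as φ in $G_j/G_{j-1}$.

The automorphism φ′ has the form (∗) and induces the identity on B. Its conjugators $g_i'$ therefore centralise $\Delta_i$ or $b_i$, so $g_i'\in A_{Z(\Delta_i)}$ for all i. It also multiplies each of $v_1,\dots,v_m$ by an element of $A_Z$. Hence φ′ lies in the group generated by:

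1. the $t_j$ twists of $v_1,\dots,v_m$ by vertices of Z;
2. the moves $\mu(C_i,x)$ with $x\in Z$;
3. the automorphisms $\mu(C_i,x)$ with $x\in Z(\Delta_i)$.

These generators commute. Indeed, they fix all the multipliers involved, and multipliers acting on the same component commute.

A generator of type 2 has its class in $\Lambda_x\cap G_j$, by Lemma 3. By (R4), a generator of type 3 is congruent modulo $G_{j-1}$ to $[a_{x,S}]^{-1}\in\Lambda_x\cap G_j$. So N is finitely generated abelian, and
$$\operatorname{rank}N\le t_j+\sum_{x\in Z\cup\bigcup_iZ(\Delta_i)}r_j(x).$$

It remains to show that $r_j(x)\ge1$ for $x\in\Delta_i-Z(\Delta_i)$. The automorphism of B induced by $a_{x,S}^n\in M$ fixes $A_{\Delta_i}$. It conjugates the other factors by $x^n$, and there is at least one other factor. Suppose it equals $\iota_g$. Then $g\in A_{Z(\Delta_i)}$, and $g^{-1}x^n\in A_{\Delta_i}$ centralises another factor. So $x^n=g$, which forces $n=0$. By Lemma 5, $[a_{x,S}]$ has infinite order in $G_j/G_{j-1}$. ∎

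### 4.4 Summing the estimates

Apply (Q3) twice, with quotients N and $\rho(M)$. Both are virtually torsion-free. Since $\sum_i|\Delta_i|=|S^\perp|-m(S)$, Lemmas 4 and 6 give
$$\operatorname{vcd}G_j-\operatorname{vcd}G_{j-1}\le t_j+c(S)+\big(m(S)-\varepsilon(S)\big)+\sum_xr_j(x)-|S^\perp|.\tag{4}$$
Sum (2) and (4) over all levels, and use (1), (3) and Lemma 1(e):
$$\operatorname{vcd}\mathrm{Out}(A_\Gamma)\le t(\Gamma)+\sum_Sc(S)+(n'-p)-n'=u(\Gamma)+t(\Gamma).$$

For $U(A_\Gamma)$, define $G_j$, H and M using standard moves only. There are then no class levels. In Lemma 2, β is never a twist, and the remaining cases use only standard moves. The groups $\Lambda_x$ are unchanged, and Lemmas 4 and 5 hold as before. In (∗) we may take $z_i=1$, and the images of $v_1,\dots,v_m$ lie in $A_L$. So only generators of type 3 are needed in Lemma 6. Thus (4) holds without the term $t_j$, and
$$\operatorname{vcd}U(A_\Gamma)\le u(\Gamma).$$

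## 5. The lower bound

### 5.1 Admissible functions

Let S be a separator with $S^\perp\ne\emptyset$. We choose some cliques, and one full component called the *root* of S.

Suppose $\varepsilon(S)=0$, and let C be a large full component meeting $S^\perp$. The map $v\mapsto\hat v$ preserves adjacency. It sends $C\cap S^\perp$ into itself, because $\hat v\in S^\perp$ is adjacent to a neighbour of v in C. So we can choose a clique
$$K_C\subseteq C\cap S^\perp\cap V_0\quad\text{with}\quad|K_C|=\omega(C\cap S^\perp).$$
Choose as root one such C with $|K_C|=\omega(S^\perp)$.

If $\varepsilon(S)=1$, then $S^\perp\cap V_0$ is a single vertex v. Take $\{v\}$ as the root and put $K_{\{v\}}=\{v\}$.

For $x\in V_0$ and $S\in\mathcal S_x$, the clique $K_S(x):=K_{C_S(x)}$ is now defined. Suppose $x\notin K_S(x)$. By maximality of the clique, $K_S(x)-\operatorname{st}x$ is nonempty. It lies in a single component of $\Gamma-\operatorname{st}x$, which we call $D_S(x)$. This component is large by Lemma 1(c), so it is an element of $\mathcal E_x$. Moreover,
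$$\partial D_S(x)\supsetneq S.\tag{5}$$
The inclusion holds because $D_S(x)$ meets $S^\perp$. It is strict by Lemma 1(a), because $D_S(x)$ meets $C_S(x)$.

Let $\mathcal E_{x,S}$ be the set of ends in $\mathcal E_x$ with boundary S. For $x\in V_0$, call $f:\mathcal E_x\to\mathbb Z$ *admissible* if the following hold for every $S\in\mathcal S_x$.

**(A1)** If $C_S(x)$ is not the root of S, then f is constant on $\mathcal E_{x,S}$.

**(A2)** If $x\notin K_S(x)$, then $f(E)=f(D_S(x))$ for all $E\in\mathcal E_{x,S}$.

These conditions only equate values of f. So the admissible functions form a free abelian group $\mathcal A_x$, with a basis consisting of the indicator functions of the parts of a partition of $\mathcal E_x$. Write $\mathcal A_x/\mathbb Z$ for the quotient by the constants.

**Lemma 7.** *$\bigoplus_{x\in V_0}\mathcal A_x/\mathbb Z$ is free abelian of rank $u(\Gamma)$.*

*Proof.* By (5), we can choose the values of an admissible function on the sets $\mathcal E_{x,S}$ in order of decreasing $|S|$. The number of free parameters at S is:

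* 0, if $x\notin K_S(x)$;
* 1, if $x\in K_S(x)$ and $C_S(x)$ is not the root;
* $|\mathcal E_{x,S}|$, if $x\in K_S(x)$ and $C_S(x)$ is the root.

Fix S and sum over $x\in V_0\cap S^\perp$. If $\varepsilon(S)=1$, we get $k+2m-2=c(S)$. If $\varepsilon(S)=0$ and the root is $C_1$, we get
$$(k+2m-1)\,\omega(S^\perp)+\sum_{i\geq2}\omega(C_i\cap S^\perp)=c(S).$$
Dividing by the constants lowers the total rank by $|V_0|=p$. ∎

**Lemma 8.** *If $x,y\in V_0$, $f\in\mathcal A_x$ and $g\in\mathcal A_y$, then $[\varphi_{x,f}]$ and $[\varphi_{y,g}]$ commute.*

*Proof.* By (R1) we may assume that x and y do not commute. Let X be the component of $\Gamma-\operatorname{st}x$ containing y, and let Y be the component of $\Gamma-\operatorname{st}y$ containing x. Both are large. After adding constants, $f(X)=g(Y)=0$, so both automorphisms fix x and y.

A component $C\ne X$ of $\Gamma-\operatorname{st}x$ avoids $\operatorname{st}y$, so it lies in one component of $\Gamma-\operatorname{st}y$. By symmetry we obtain the following well-known fact.

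> (†) If a component $C\neq X$ of $\Gamma-\operatorname{st}x$ meets a component $D\ne Y$ of $\Gamma-\operatorname{st}y$, then $C=D$.

We claim that $f(E)g(E)=0$ for every $E\in\mathcal E_x\cap\mathcal E_y$. Suppose not, and take a counterexample E with $S=\partial E$ maximal.

Suppose $C_S(x)\ne C_S(y)$. One of them, say $C_S(x)$, is not the root. By Lemma 1(a), $X=C_S(y)\in\mathcal E_{x,S}$. Then (A1) gives $f(E)=f(X)=0$, a contradiction.

So $C_S(x)=C_S(y)$. Put $K=K_S(x)=K_S(y)$. If $y\in K$, then $x\notin K$ and $D_S(x)=X$, so $f(E)=0$ by (A2). Hence $y\notin K$, and likewise $x\notin K$. By (A2),
$$f(D_S(x))\ne0\quad\text{and}\quad g(D_S(y))\neq0.$$
In particular $D_S(x)\ne X$ and $D_S(y)\ne Y$. A vertex of $K\cap D_S(x)$ is therefore outside $\operatorname{st}y$, so it lies in $D_S(y)$. By (†), $D_S(x)=D_S(y)$. This end is a counterexample with larger boundary, by (5). The claim follows.

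For a vertex v, the definitions give $\varphi_{x,f}(v)=x^avx^{-b}$ and $\varphi_{y,g}(v)=y^{a'}vy^{-b'}$, where we take the exponents to be zero on the star of the multiplier. By (†) and the claim, $aa'=bb'=0$. Since both automorphisms fix x and y, the two composites agree on v. ∎

**Lemma 9.** *The homomorphism $\bigoplus_{x\in V_0}\mathcal A_x/\mathbb Z\to U(A_\Gamma)$ given by $(f_x)\mapsto\prod_x[\varphi_{x,f_x}]$ is injective.*

*Proof.* Suppose $\prod_x\varphi_{x,f_x}=\iota_g$. By Lemma 1(c), each factor fixes the homology classes of the vertices of $V_0$. So in homology the product adds $\sum_x\big(f_x(v^+)-f_x(v^-)\big)x$ to v. The sum is over those x for which $\{v\}$ is a component of $\Gamma-\operatorname{st}x$. All these coefficients must vanish, so we may regard $f_x$ as a function on the vertices of $\Gamma-\operatorname{st}x$.

The product now sends each v to $g_vvg_v^{-1}$, where each $x\in V_0-\operatorname{st}v$ has exponent sum $f_x(v)$ in $g_v$. By (Q1), $g^{-1}g_v\in A_{\operatorname{st}v}$. Hence $f_x(v)$ is the exponent sum of x in g, for every $v\notin\operatorname{st}x$. So $f_x$ is constant. ∎

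Let W be the image of this homomorphism. It is free abelian of rank $u(\Gamma)$ and is generated by Γ-Whitehead automorphisms. Together with Section 4, this proves all the statements of Theorem A about $U(A_\Gamma)$.

### 5.2 Adding twists

Suppose $\operatorname{st}v\subseteq\operatorname{st}w$. Each component of $\Gamma-\operatorname{st}w$ lies in a component of $\Gamma-\operatorname{st}v$. This defines a map $\mathcal E_w\to\mathcal E_v$, where we keep the sign if both components are single vertices.

**Lemma 10.** *Let $v,w\in V_0$ be distinct with $\operatorname{st}v\subseteq\operatorname{st}w$. If $f\in\mathcal A_v$, then its pullback $f'$ to $\mathcal E_w$ is admissible.*

*Proof.* Let $S\in\mathcal S_w$. The supports of the ends in $\mathcal E_{w,S}$ have boundary S and avoid $\operatorname{st}v$. So $v\notin S$.

Suppose there is $s\in S-\operatorname{st}v$. These supports, and $D_S(w)$ if it is defined, are connected, avoid $\operatorname{st}v$ and are adjacent to s. So they lie in one large component of $\Gamma-\operatorname{st}v$. Then $f'$ takes a single value on all of them, and (A1) and (A2) hold at S.

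Otherwise $S\in\mathcal S_v$. Since v and w are adjacent, $C_S(v)=C_S(w)$. So $\mathcal E_{v,S}=\mathcal E_{w,S}$, and $f'=f$ on this set. This gives (A1). If $w\notin K:=K_S(w)$, then $\emptyset\neq K-\operatorname{st}w\subseteq K-\operatorname{st}v$. Hence $v\notin K$ and $D_S(w)\subseteq D_S(v)$. So (A2) for f implies (A2) for $f'$. ∎

Choose a linear order ≺ on V along which valence is non-decreasing. Let R be the set of pairs $(v,w)$ with $v\prec w$ and $\operatorname{st}v\subseteq\operatorname{st}w$. It is a transitive relation with $t(\Gamma)$ elements. For $(v,w)\in R$, let $\tau_{v,w}$ be the twist $v\mapsto vw$. Let $\mathcal T$ be the group these twists generate.

An element of $\mathcal T$ sends each v into the free abelian group on $\{w:\operatorname{st}w\supseteq\operatorname{st}v\}$. So $\mathcal T$ acts faithfully on $H_1(A_\Gamma)$, as the group of unitriangular integer matrices with off-diagonal entries supported on R. In particular it embeds in $\mathrm{Out}(A_\Gamma)$. Elements of W change the homology class of v only by vertices outside $\operatorname{st}v$, so $W\cap\mathcal T=1$.

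Put $V_1=V_0\cup Z(V)$. By Lemma 1(d), $w\in V_1$ whenever $(v,w)\in R$. Let $\mathcal T_0$ be generated by the $\tau_{v,w}$ with $v\in V_1$, and let $\mathcal T_1$ be generated by the others. The matrix description shows that:

* $\mathcal T_0$ is torsion-free nilpotent and $\mathcal T_1$ is free abelian;
* $\mathcal T_0\cap\mathcal T_1=1$, and their Hirsch lengths add up to $t(\Gamma)$.

We claim that
$$[\tau_{v,w}]\text{ commutes with }[\varphi_{x,f}]\text{ whenever }x\ne v.\tag{6}$$
If $x\in\operatorname{st}w$, this is (R1). Otherwise v and w lie in one large component of $\Gamma-\operatorname{st}x$. Add a constant to make f vanish there, and apply (R2) to the move $\tau_{v,w}$.

By (6), W and $\mathcal T_1$ generate a free abelian group $W'=W\times\mathcal T_1$. For $x\in V_1$, let $W'_x\le W'$ be generated by the twists $\tau_{d,x}$ with $d\notin V_1$ and, if $x\in V_0$, by the classes $[\varphi_{x,f}]$ with $f\in\mathcal A_x$. These subgroups generate $W'$.

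Let $\tau=\tau_{v,w}$ be a generator of $\mathcal T_0$. For $x\ne v$ it centralises $W'_x$, by (6) and the matrix description. For $e=\pm1$, evaluation on generators gives
$$\tau^e\,\tau_{d,v}\,\tau^{-e}=\tau_{d,v}\,\tau_{d,w}^e,$$
$$\tau^e\,\varphi_{v,f}\,\tau^{-e}=\varphi_{v,f}\,\Big(\varphi_{w,f'}\prod_d\tau_{d,w}^{\,f(d^+)-f(d^-)}\Big)^e.$$
In the second formula $f'$ is the pullback of f, and d runs over the one-vertex components of $\Gamma-\operatorname{st}v$ adjacent to w. Such a vertex d has $\operatorname{st}d\subsetneq\operatorname{st}w$. It is not central, and it is not in $V_0$ by Lemma 1(c). If w is central, then $\varphi_{w,f'}$ is trivial; otherwise $f'$ is admissible by Lemma 10. Hence
$$\tau^e\alpha\tau^{-e}\in\alpha W'_w\qquad\text{for all }\alpha\in W'_v.$$

Since $v\prec w$, the group $\mathcal T_0$ preserves the filtration of $W'$ by the subgroups $\langle W'_y:y\succeq x\rangle$. It acts trivially on the successive quotients. Also $W'\cap\mathcal T_0=1$, because $W\cap\mathcal T=1$ and $\mathcal T_1\cap\mathcal T_0=1$. Therefore
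$$W'\rtimes\mathcal T_0\le\mathrm{Out}(A_\Gamma)$$
is finitely generated, torsion-free and nilpotent, of Hirsch length $u(\Gamma)+t(\Gamma)$. With (Q3) and Section 4, this completes the proof of Theorem A. ∎

## 6. Triangle-free graphs and examples

*Proof of Corollary B.* There are no central vertices. Since Γ has no triangles, $\operatorname{st}v\subseteq\operatorname{st}w$ with $v\ne w$ holds exactly when v is a leaf attached to w. So $t(\Gamma)=\ell$. As Γ is connected and not a star, the link of a leaf is not maximal. Hence $\mathcal T_0=1$, and the free abelian group $W'$ realises the vcd.

Now assume Γ has no squares, and put $n=|V|$. Two vertices have at most one common neighbour. So the non-leaves have distinct maximal links, and $p=n-\ell$.

The one-vertex separators are the cut vertices a. All $\delta(a)$ components of $\Gamma-a$ are full and meet $\operatorname{lk}a$. So $c(\{a\})=(k+2m-2)+k=2(\delta(a)-1)$. These terms sum to $2(\pi-1)$.

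If S is a separator with $|S|\ge2$ and $S^\perp\neq\emptyset$, then $S^\perp$ is a single vertex x. Either $m=1$ and $c(S)=k$, or $m=0$ and $c(S)=k-1$. In both cases $c(S)$ is the number of full components not containing x. So these terms sum to the number of pairs $(x,D)$, where D is a component of $\Gamma-\operatorname{st}x$ with $|\partial D|\geq2$.

For such a pair there is a cycle through x and D, so D meets a piece $B\ni x$ that contains a cycle. This piece is unique, since D lies in one component of $\Gamma-x$. Each component of $\Gamma-B$ is attached to B at one vertex, so $D\cap B$ is a component of $B-\operatorname{st}x$. Conversely, each component of $B-\operatorname{st}x$ has at least two neighbours in $\operatorname{lk}x$, by 2-connectivity. The number of pairs is therefore $\sigma+\sum_B|B|$, summed over the pieces that contain a cycle.

The sum of $|B|-1$ over all pieces is $n-1$. So over the pieces containing a cycle, $\sum_B|B|=n-1-\pi+2\pi_c$. Altogether,
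$$u+t=2(\pi-1)+(\sigma+n-1-\pi+2\pi_c)-(n-\ell)+\ell=\pi+2\ell+2\pi_c+\sigma-3.\qquad∎$$

**Examples.**

* For a tree that is not a star, $\pi=e$ and $\pi_c=\sigma=0$, which gives $e+2\ell-3$. For the other graphs in the second part of Corollary B, the vcd exceeds the lower bound of [BCV] by exactly $2(\pi_c-1)+\sigma$.
* For $F_n$ with $n\geq2$, the only separator is ∅. It has $c=2n-2$, and $p=1$, $t=0$, giving $2n-3$.
* For $\mathbb Z^n$ there are no separators, $p=0$ and $t=\binom n2$.
* For a string of $d\ge2$ diamonds, $3d-1$ separators contribute, each with $c=2$. Also $p=2d-1$ and $t=0$, giving $4d-1$. Compare [DW, §6.3].
* For $\mathbb Z^2*\mathbb Z^3*\mathbb Z^4$ we have $c(\emptyset)=13$, $p=9$ and $t=10$. So $\operatorname{vcd}U=4$ and $\operatorname{vcd}\mathrm{Out}=14$.
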